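\documentclass[10pt]{amsart}
\usepackage{fullpage, amsthm, amsmath, amsfonts, amssymb}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\crit}{\dot H^{1/2}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{ppn}[lem]{Proposition}
\newtheorem{defn}[lem]{Definition}

\title{Scattering or divergence of the critical norm for the \\ cubic hyperbolic Schr\"odinger equation in dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the cubic hyperbolic (normal dispersion) nonlinear Schr\"odinger equation on $\R^{1+3}$, with either sign of the nonlinearity and arbitrary data in the critical space $\crit$. We prove that every solution either scatters or has critical norm tending to infinity at the end of its lifespan. At a finite blow--up time $T_+$, the norm is at least $c|\log(T_+-t)|^{1/4}$ for all $t$ near $T_+$, where $c$ is an absolute constant. For a global solution of finite mass that does not scatter, the norm grows at least like $t^{1/4}$. No symmetry is assumed. The proof rests on virial identities across null planes of the dispersion, from which the nonlinearity drops out. They yield an $L^4_{t,x}$ estimate that involves the critical norm only at the two ends of a time interval.
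\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the Cauchy problem
\begin{align}\label{nls}
\left\{
\begin{array}{l}
i\partial_t u + \cL u = \mu |u|^2 u, \quad (t,x) \in \R \times \R^3, \\
u(0) = u_0 \in \crit(\R^3),
\end{array}
\right.
\end{align}
where $\mu \in \{\pm 1\}$ and
$$
\cL := \partial_{x_1}^2 + \partial_{x_2}^2 - \partial_{x_3}^2.
$$
Equation \eqref{nls} is called the \emph{hyperbolic} or \emph{nonelliptic} cubic Schr\"odinger equation. A linear change of variables and complex conjugation reduce any nondegenerate indefinite second order dispersion on $\R^3$ to this one. For $\mu = -1$, \eqref{nls} is the basic model for an optical pulse in a Kerr medium with normal group velocity dispersion (see \cite{ss} \cite{dls}).

For sufficiently regular and decaying data, the flow conserves the mass $\int |u|^2 dx$ and the energy
\begin{align*}
E(u) := \frac12 \int |\partial_{x_1} u|^2 + |\partial_{x_2} u|^2 - |\partial_{x_3} u|^2 \, dx + \frac{\mu}{4} \int |u|^4 \, dx.
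\end{align*}
The energy is indefinite for both values of $\mu$, so there is no defocusing case. The space $\crit$ is \emph{critical}, since its norm is invariant under the symmetry
\begin{align}\label{scaling}
u(t,x) \mapsto \lambda u(\lambda^2 t, \lambda x).
\end{align}

The group $e^{it\cL}$ satisfies the same dispersive estimates as $e^{it\Delta}$, and so the local theory of \eqref{nls} is that of the elliptic equation. Each $u_0 \in \crit$ gives rise to a unique solution on a maximal interval $I_{\max}(u) = (T_-,T_+)$. If $u_0$ is small, then $T_+ = +\infty$ and $u$ \emph{scatters}: for some $u_+ \in \crit$,
\begin{align}\label{scatter}
\lim_{t \rightarrow +\infty} \| u(t) - e^{it\cL} u_+ \|_{\crit} = 0.
\end{align}

There are few rigorous results for large data. Ghidaglia and Saut studied the Cauchy problem and virial identities with quadratic weights for nonelliptic equations in \cite{gs93}, and they showed in \cite{gs96} that there are no localized traveling waves. Special solutions that do not decay in space are constructed in \cite{knz} \cite{cf}. For the planar equation, Dodson, Marzuola, Pausader, and Spirn \cite{dmps} obtained profile decompositions as a step towards large data scattering. The analysis of singularity formation for \eqref{nls} is among the open problems listed by Dumas, Lannes, and Szeftel \cite[Section 4.2]{dls}.

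Our subject is the behavior of the critical norm of a solution that does not scatter. We briefly recall some results on this question for the elliptic equation, in which $\cL$ is replaced by $\Delta$. In the defocusing case, Kenig and Merle \cite{km} proved that a solution which is bounded in $\crit$ on its whole lifespan is global and scatters. The boundedness hypothesis was recently removed for data in $H^s$, $s > 1/2$, in \cite{sz}, and for radial data in $\crit$ in \cite{csswz}. In the focusing case, Merle and Rapha\"el \cite{mr} proved that a radial $H^1$ solution that blows up at a finite time $T_+$ satisfies $\| u(t) \|_{\crit} \geq |\log(T_+-t)|^{\gamma}$ near $T_+$, for some $\gamma > 0$. All of these arguments use the ellipticity of $\Delta$, through a Morawetz inequality or through the energy.

For \eqref{nls} we prove both a scattering criterion and a logarithmic lower bound, without symmetry and without any regularity beyond $\crit$. Our main result is the following.

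\begin{thm}\label{thm1}
There is an absolute constant $c_0 > 0$ with the following property. Let $\mu \in \{\pm 1\}$, let $u_0 \in \crit(\R^3)$, and let $u$ be the solution to \eqref{nls} on $I_{\max}(u) = (T_-,T_+)$. Then exactly one of the following holds.
\begin{enumerate}
\item[(i)] $T_+ = +\infty$ and $u$ scatters in the sense of \eqref{scatter}.
\item[(ii)] $T_+ < +\infty$, and for all $t$ sufficiently close to $T_+$,
\begin{align}\label{lograte}
\| u(t) \|_{\crit} \geq c_0 |\log(T_+ - t)|^{1/4}.
\end{align}
\item[(iii)] $T_+ = +\infty$ and $\lim_{t \rightarrow +\infty} \| u(t) \|_{\crit} = +\infty$. If also $u_0 \in L^2$, then for all sufficiently large $t$,
\begin{align}\label{powerrate}
\| u(t) \|_{\crit} \geq c_0 \| u_0 \|_{L^2}^{-1} \, t^{1/4}.
\end{align}
\end{enumerate}
The corresponding statement holds as $t \rightarrow T_-$.
\end{thm}

In particular, a bound along a single sequence of times is enough for scattering:
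\begin{align*}
\liminf_{t \rightarrow T_+} \| u(t) \|_{\crit} < +\infty \implies T_+ = +\infty \mbox{ and $u$ scatters.}
\end{align*}
This rules out nonzero traveling waves, breathers, and all other solutions that are recurrent in $\crit$ up to scaling, translation, and phase. For the Navier--Stokes equations, the analogous step from a uniform critical bound to a bound along a sequence is the one from \cite{ess} to \cite{ser}. Theorem \ref{thm1} does not decide whether cases (ii) and (iii) occur, and we do not claim that the exponents are optimal. A self--similar singularity with an $|x|^{-1}$ tail would formally correspond to the exponent $1/2$ in \eqref{lograte}.

We now outline the proof. Since the critical norm is controlled only at isolated times, we do not use concentration compactness. Instead we compare upper and lower bounds for the scale invariant quantity
\begin{align}\label{theta}
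\Theta(t,\tau) := \tau^{-1/2} \int_{\max\{0,t-\tau\}}^{t} \int |u(s,x)|^4 \, dx \, ds, \qquad 0 \leq t < T_+, \quad \tau > 0.
\end{align}

For the upper bound we use orthonormal coordinates $(a,b,y)$ in which $\cL = 2\partial_a\partial_b + \partial_y^2$. The mass flux across a plane $\{a = \mathrm{const}\}$ is then the momentum in the direction $\partial_b$, which is \emph{tangent} to the plane. The nonlinear pressure therefore integrates to zero on each such plane, and we obtain a monotone quantity for both signs of $\mu$. By monotonicity, this quantity is bounded throughout a time interval by the critical norms at the two ends. The associated interaction identity controls $\partial_b |u|^2$ in $L^2_{t,a}L^1_{b,y}$. Combining four choices of coordinates, we convert this into an $L^4_{t,x}$ bound. To treat infinite mass and short time scales, we first subtract a free wave carrying the low frequencies.

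For the lower bound we use only the dispersive estimate. If $\Theta$ is small, in a weighted sense, at all scales above $T_+ - t$, then the free evolution from a well chosen time is small, and $u$ can be continued. Together, the two bounds show that near a blow--up time, $u(t)$ has size $\gtrsim \| u(t) \|_{\crit}^{-1}$ around every frequency between a fixed one and $(T_+-t)^{-1/2}$. Summing over these frequencies gives \eqref{lograte}.

Several of our tools have elliptic antecedents. Interaction Morawetz estimates and their frequency localized forms are due to Colliander, Keel, Staffilani, Takaoka, and Tao \cite{ckstt1} \cite{ckstt2}. Our interaction identity is a null version of the directional identities of Planchon and Vega \cite{pv} (see also \cite{cgt} \cite{sz}). The splitting of the data by frequency is in the spirit of Bourgain \cite{bou}, and the lower bound is a relative of the scattering criteria of Tao \cite{tao} and of Dodson and Murphy \cite{dm}.

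Section 2 collects the harmonic analysis and the local theory that we need. In Section 3 we derive the virial identities and the upper bounds for the $L^4_{t,x}$ norm. In Section 4 we prove the lower bound and deduce Theorem \ref{thm1}.

\section{Preliminaries}

We write $X \lesssim Y$ if $X \leq CY$ with an absolute constant $C$. The Fourier transform is normalized to be unitary, and $H^\infty := \bigcap_k H^k(\R^3)$.

\subsection{Harmonic analysis}

We measure the size of a function near a given frequency by a continuous form of the frequency envelopes in \cite{taobook}.

\begin{defn}
For $f \in \crit$ and $N > 0$, let
\begin{align*}
\alpha_f(N) := \left( \int \min \left\{ \frac{|\xi|}{N}, \frac{N}{|\xi|} \right\}^{1/8} |\xi| |\hat f(\xi)|^2 \, d\xi \right)^{1/2}.
\end{align*}
\end{defn}

We have $\alpha_f(N) \leq \| f \|_{\crit}$, and $\alpha_f(N) \rightarrow 0$ as $N \rightarrow 0$ by dominated convergence. The definition and Fubini's theorem also give
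\begin{align}
\alpha_f(N') &\leq (N/N')^{1/16} \alpha_f(N) \quad \mbox{for } 0 < N' \leq N, \label{slow} \\
\int_0^\infty \alpha_f(N)^2 \frac{dN}{N} &= 16 \| f \|_{\crit}^2. \label{square}
\end{align}

Let $P$ be the sharp Fourier projection to $\{ |\xi| \leq 1 \}$.

\begin{lem}\label{lemsplit}
Let $f \in \crit$ and $w(t) = e^{it\cL} Pf$. Then for all $t$,
\begin{align*}
\| f - Pf \|_{L^2} \leq \alpha_f(1), \qquad \| \nabla w(t) \|_{L^2} \leq \alpha_f(1), \qquad
\| w(t) \|_{W^{1,4}} + \| w(t) \|_{W^{1,\infty}} \lesssim \alpha_f(1).
\end{align*}
\end{lem}

\begin{proof}
The weight in $\alpha_f(1)^2$ is $|\xi|^{7/8}$ for $|\xi| \geq 1$ and $|\xi|^{9/8}$ for $|\xi| \leq 1$. This gives the first bound, as well as $\| w(t) \|_{\dot H^s} \leq \alpha_f(1)$ for every $s \geq 9/16$. The rest follows from the embeddings $\dot H^{3/4} \hookrightarrow L^4$ and $\dot H^{3/4} \cap \dot H^2 \hookrightarrow L^\infty$.
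\end{proof}

We also need a weak type inequality of John and Nirenberg. Below, $f_R$ denotes the average of $f$ over a cube $R$.

\begin{lem}\label{lemjn}
Let $f \in L^1(\R^3)$, and suppose that
\begin{align*}
\sum_i \frac{1}{|R_i|} \left( \int_{R_i} |f - f_{R_i}| \, dx \right)^2 \leq K
\end{align*}
for every countable family of disjoint open cubes $R_i$. Then $\lambda^2 |\{ |f| > \lambda \}| \lesssim K$ for all $\lambda > 0$.
\end{lem}

Indeed, \cite[Lemma 3]{jn} with exponent $2$ states that $\lambda^2 |\{ x \in R : |f - f_R| > \lambda \}| \lesssim K$ for every cube $R$. Lemma \ref{lemjn} follows by letting $R$ increase to $\R^3$, since then $f_R \rightarrow 0$.

\subsection{Local well--posedness}

The kernel of $e^{it\cL}$ is a product of three one dimensional Schr\"odinger kernels, so its modulus is $(4\pi|t|)^{-3/2}$. By interpolation,
\begin{align}\label{disp}
\| e^{it\cL} f \|_{L^4} \lesssim |t|^{-3/4} \| f \|_{L^{4/3}}.
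\end{align}
For an interval $J$, define
\begin{align*}
\| u \|_{S(J)} := \| u \|_{L^8_t L^4_x(J \times \R^3)}, \qquad
\| u \|_{W(J)} := \| |\nabla|^{1/2} u \|_{(L^\infty_t L^2_x \cap L^{8/3}_t L^4_x)(J \times \R^3)}.
\end{align*}
Sobolev embedding and interpolation give $\| u \|_{S(J)} \lesssim \| |\nabla|^{1/2} u \|_{L^8_t L^{12/5}_x} \lesssim \| u \|_{W(J)}$.

\begin{defn}
A solution to \eqref{nls} on an interval $I \ni 0$ is a function $u \in C(I;\crit)$ such that $\| u \|_{W(J)} < +\infty$ for all compact $J \subset I$ and
\begin{align}\label{duhamel}
u(t) = e^{it\cL} u_0 - i\mu \int_0^t e^{i(t-s)\cL} (|u|^2 u)(s) \, ds, \quad t \in I.
\end{align}
\end{defn}

The Strichartz estimates (see \cite{kt}) and the fractional Leibniz rule (see \cite{cw}) give, for $t_0 \in J$,
\begin{align*}
\| u \|_{W(J)} &\lesssim \| u(t_0) \|_{\crit} + \| |\nabla|^{1/2} (i\partial_t + \cL) u \|_{L^{8/5}_t L^{4/3}_x(J \times \R^3)}, \\
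\| |\nabla|^{1/2} (u_1 u_2 u_3) \|_{L^{8/5}_t L^{4/3}_x(J \times \R^3)} &\lesssim \sum_{i=1}^3 \| u_i \|_{W(J)} \prod_{l \neq i} \| u_l \|_{S(J)}.
\end{align*}
The same estimates hold with any nonnegative number of derivatives in place of $1/2$. They are all that is used in the contraction argument of Cazenave and Weissler \cite{caw}. That argument, applied on subintervals where the $S$ norm is small, yields the following standard facts.

\begin{ppn}[Local theory]\label{lwp}
For every $u_0 \in \crit$ there is a unique solution $u$ to \eqref{nls} on a maximal open interval $I_{\max}(u) = (T_-,T_+)$. It has the following properties.
\begin{enumerate}
\item[(a)] If $\| u \|_{S([0,T_+))} < +\infty$, then $T_+ = +\infty$ and $u$ scatters.
\item[(b)] If $0 < T < T_+$ and $u_{0,n} \rightarrow u_0$ in $\crit$, then for large $n$ the solution $u_n$ with data $u_{0,n}$ exists on $[0,T]$, and $\| u_n - u \|_{W([0,T])} \rightarrow 0$.
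\item[(c)] If $u_0 \in H^\infty$, then $u \in C^1(I_{\max}(u);H^\infty)$.
\end{enumerate}
\end{ppn}

\section{Spacetime Bounds Via a Null Virial Identity}

The goal of this section is to bound the $L^4_{t,x}$ norm of a solution using its critical norm at only two times. The first estimate is for solutions of finite mass.

\begin{ppn}\label{prop1}
Let $u$ be a solution to \eqref{nls} on $[0,T]$ with $u_0 \in L^2 \cap \crit$. Then
\begin{align*}
\int_0^T \int |u|^4 \, dx \, dt \lesssim \| u_0 \|_{L^2}^2 \left( \| u_0 \|_{\crit}^2 + \| u(T) \|_{\crit}^2 \right).
\end{align*}
\end{ppn}

The second applies to all solutions. The role of the mass is played by $\alpha^2/N$, which bounds the mass above frequency $N$ at one end of the interval.

\begin{ppn}\label{prop2}
There is an absolute constant $\delta \in (0,1)$ with the following property. Let $u$ be a solution to \eqref{nls} on $[0,T]$, let $t_* \in \{0,T\}$, and let $N > 0$. Set
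\begin{align*}
A = 1 + \| u_0 \|_{\crit} + \| u(T) \|_{\crit}, \qquad \alpha = \alpha_{u(t_*)}(N).
\end{align*}
If $I \subset [0,T]$ is a compact interval containing $t_*$ and $A^2 \alpha^2 N^2 |I| \leq \delta$, then
\begin{align*}
\int_I \int |u|^4 \, dx \, dt \lesssim \frac{A^2 \alpha^2}{N}.
\end{align*}
\end{ppn}

It suffices to prove both propositions for $u_0 \in H^\infty$. To see this, let $u_{0,n}$ be the Fourier restriction of $u_0$ to $\{1/n \leq |\xi| \leq n\}$, and apply Proposition \ref{lwp}(b). Then $u_n \rightarrow u$ in $C([0,T];\crit)$ and in $S([0,T])$, hence in $L^4([0,T] \times \R^3)$. Thus all the quantities above converge. In Proposition \ref{prop2}, the smooth case with constant $\delta$ gives the general case with constant $\delta/2$. For the rest of this section we assume that $u \in C^1([0,T];H^\infty)$.

\subsection{Virial identities across null planes}

Write $x = (x',x_3)$ and let $\Omega = \{ (\pm 1,0), (0,\pm 1) \}$. To each $\omega \in \Omega$ we attach the orthonormal coordinates
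\begin{align*}
a = \frac{\omega \cdot x' + x_3}{\sqrt 2}, \qquad b = \frac{\omega \cdot x' - x_3}{\sqrt 2}, \qquad y = \omega^\perp \cdot x'.
\end{align*}
In these coordinates $\cL = 2 \partial_a \partial_b + \partial_y^2$. The four vector fields $\partial_b = (\omega \cdot \nabla_{x'} - \partial_{x_3})/\sqrt 2$ span $\R^3$. We do not display the dependence on $\omega$.

For $h \in H^\infty$, define functions of $a \in \R$ by
\begin{align*}
\rho = \int_{\R^2} |h|^2 \, db \, dy, \qquad j = \im \int_{\R^2} \bar h \, \partial_b h \, db \, dy, \qquad k = \int_{\R^2} |\partial_b h|^2 \, db \, dy.
\end{align*}
These functions and all their derivatives are bounded and integrable. We also set
\begin{align*}
\cM[h](a) := \int_\R \sgn(a' - a) j(a') \, da', \qquad Q[h] := \int_\R (\rho k - j^2) \, da.
\end{align*}
Let $\tilde h(a,\beta,\zeta)$ be the Fourier transform of $h$ in $(b,y)$. Then $\rho$, $j$, and $k$ are the integrals of $|\tilde h|^2 \, d\beta \, d\zeta$ against $1$, $\beta$, and $\beta^2$. Hence $\rho k \geq j^2$, and by Plancherel's theorem
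\begin{align}\label{mbound}
\| \cM[h] \|_{L^\infty} \leq \int |\beta| |\tilde h|^2 \, da \, d\beta \, d\zeta \leq \| h \|_{\crit}^2.
\end{align}

\begin{lem}\label{lemvir}
Let $J$ be a compact interval, and let $h \in C^1(J;H^\infty)$ solve $i\partial_t h + \cL h = G$. Fix $\omega \in \Omega$, and set
\begin{align*}
\sigma_0 = 2 \im \int_{\R^2} \bar h G \, db \, dy, \qquad \sigma_1 = 2 \re \int_{\R^2} \overline{\partial_b h} \, G \, db \, dy.
\end{align*}
Then
\begin{align}\label{laws}
\partial_t \rho + 2 \partial_a j = \sigma_0, \qquad \partial_t j + 2 \partial_a k = \sigma_1.
\end{align}
Moreover, with $m = \sup_{t \in J} \| h(t) \|_{L^2}^2$ and $B = \sup_{t \in J} \| \cM[h(t)] \|_{L^\infty}$,
\begin{align}\label{inter}
4 \int_J Q[h(t)] \, dt \leq 2mB + B \| \sigma_0 \|_{L^1(J \times \R)} + m \| \sigma_1 \|_{L^1(J \times \R)}.
\end{align}
\end{lem}

\begin{proof}
The partial Fourier transform solves the transport equation
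$$
\partial_t \tilde h + 2\beta \partial_a \tilde h = -i\zeta^2 \tilde h - i \tilde G.
$$
Therefore $(\partial_t + 2\beta \partial_a) |\tilde h|^2 = 2 \im ( \overline{\tilde h} \tilde G )$. Integrating in $(\beta,\zeta)$ against $1$ and $\beta$ gives \eqref{laws}.

Write $\cM = \cM[h(t)]$. By its definition and \eqref{laws},
\begin{align}\label{mder}
\partial_a \cM = -2j, \qquad \partial_t \cM(a) = 4k(a) + \int_\R \sgn(a'-a) \sigma_1(a') \, da'.
\end{align}
An integration by parts now gives
\begin{align*}
\frac{d}{dt} \int \rho \cM \, da &= \int \rho \, \partial_t \cM \, da + 2 \int j \, \partial_a \cM \, da + \int \sigma_0 \cM \, da \\
&= 4 Q[h] + \iint \sgn(a'-a) \rho(a) \sigma_1(a') \, da' \, da + \int \sigma_0 \cM \, da.
\end{align*}
We integrate over $J$ and use $|\int \rho \cM \, da| \leq mB$ to obtain \eqref{inter}.
\end{proof}

Take $h = u$ and $G = \mu |u|^2 u$ in Lemma \ref{lemvir}. Since
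\begin{align}\label{cancel}
\im \left( \bar u \, |u|^2 u \right) = 0, \qquad \re \int_{\R^2} \overline{\partial_b u} \, |u|^2 u \, db \, dy = \frac14 \int_{\R^2} \partial_b |u|^4 \, db \, dy = 0,
\end{align}
both source terms vanish, whatever the sign of $\mu$. By \eqref{mder}, $\cM[u(t)](a)$ is then nondecreasing in $t$ for each fixed $a$. Applying \eqref{mbound} at the times $0$ and $T$, we conclude that
\begin{align}\label{ends}
\sup_{t \in [0,T]} \| \cM[u(t)] \|_{L^\infty} \leq \max \left\{ \| u_0 \|_{\crit}^2, \| u(T) \|_{\crit}^2 \right\}.
\end{align}

\subsection{Coercivity of the interaction term}

Each $Q[h]$ involves only one derivative of $h$. We show that the four of them together control the $L^4$ norm.

\begin{lem}\label{lemcoer}
For all $h \in H^\infty$,
\begin{align*}
\| h \|_{L^4}^4 \lesssim \sum_{\omega \in \Omega} Q[h].
\end{align*}
\end{lem}

\begin{proof}
Let $g = |h|^2$. For a measurable set $U \subset \R^3$, define
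\begin{align*}
V(U) := \sum_{\omega \in \Omega} \int_\R \left( \int_{\R^2} \chi_U |\partial_b g| \, db \, dy \right)^2 da.
\end{align*}
We record three properties of $V$.

First, for each real number $\beta$ we have $\partial_b g = 2 \re \left( \bar h (\partial_b h - i\beta h) \right)$. By Cauchy--Schwarz on the plane with coordinate $a$,
\begin{align*}
\left( \int_{\R^2} |\partial_b g| \, db \, dy \right)^2 \leq 4 \rho \left( k - 2\beta j + \beta^2 \rho \right).
\end{align*}
If $\rho(a) = 0$, the left side vanishes. Otherwise we choose $\beta = j(a)/\rho(a)$. This gives
\begin{align}\label{v1}
V(\R^3) \leq 4 \sum_{\omega \in \Omega} Q[h].
\end{align}
Second, $\sum s_i^2 \leq (\sum s_i)^2$ for nonnegative numbers $s_i$, and so
\begin{align}\label{v2}
\sum_i V(U_i) \leq V(U) \quad \mbox{if the sets $U_i \subset U$ are disjoint.}
\end{align}
Third, let $R$ be a cube of side $r$. The vector fields $\partial_b$ span $\R^3$, and on $R$ each coordinate $a$ ranges over an interval of length at most $\sqrt 3 r$. Cauchy--Schwarz in $a$ therefore gives
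\begin{align}\label{v3}
\int_{U \cap R} |\nabla g| \, dx \lesssim \sum_{\omega \in \Omega} \int_{U \cap R} |\partial_b g| \, dx \lesssim r^{1/2} V(U \cap R)^{1/2}.
\end{align}

We now combine Lemma \ref{lemjn} with Maz'ya's truncation method (see \cite{maz}). For $n \in \Z$, let
\begin{align*}
U_n = \{ 2^n < g < 2^{n+1} \}, \qquad g_n = \min \{ (g - 2^n)_+, 2^n \}.
\end{align*}
The function $g_n$ is integrable and Lipschitz, and $\nabla g_n = \chi_{U_n} \nabla g$ almost everywhere. By the Poincar\'e inequality and \eqref{v3}, every cube $R$ of side $r$ satisfies
\begin{align*}
\frac{1}{|R|} \left( \int_R |g_n - (g_n)_R| \, dx \right)^2 \lesssim \frac{1}{r} \left( \int_{U_n \cap R} |\nabla g| \, dx \right)^2 \lesssim V(U_n \cap R).
\end{align*}
By \eqref{v2}, the hypothesis of Lemma \ref{lemjn} holds for $g_n$ with $K \lesssim V(U_n)$. Since $g_n = 2^n$ where $g \geq 2^{n+1}$, we obtain
\begin{align*}
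4^n |\{ g \geq 2^{n+1} \}| \lesssim V(U_n).
\end{align*}
The sets $U_n$ are disjoint. Summing in $n$ and using \eqref{v2} once more, we find that $\int g^2 \, dx \lesssim V(\R^3)$. The lemma follows from \eqref{v1}.
\end{proof}

\subsection{Proofs of Proposition \ref{prop1} and Proposition \ref{prop2}}

\begin{proof}[Proof of Proposition \ref{prop1}]
We apply Lemma \ref{lemvir} to $h = u$ on $[0,T]$. By \eqref{cancel} we have $\sigma_0 = \sigma_1 = 0$, and so $m = \| u_0 \|_{L^2}^2$ by \eqref{laws}. The quantity $B$ is bounded by \eqref{ends}. Summing \eqref{inter} over $\omega$ and applying Lemma \ref{lemcoer} gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop2}]
Apply the scaling \eqref{scaling} with $\lambda = 1/N$. It preserves $A$, turns $\alpha$ into the value of the new envelope at frequency $1$, multiplies $|I|$ by $N^2$, and multiplies $\int_I \int |u|^4$ by $N$. We may therefore assume that $N = 1$, so that
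\begin{align}\label{hyp}
A^2 \alpha^2 |I| \leq \delta.
\end{align}
We may also assume that $\alpha > 0$, since otherwise $u = 0$. Note that $\alpha \leq A$ and $1 \leq A$. Define
\begin{align*}
w(t) = e^{i(t-t_*)\cL} P u(t_*), \qquad h = u - w.
\end{align*}
Then $h$ satisfies the hypotheses of Lemma \ref{lemvir} with $G = \mu |u|^2 u$. By \eqref{cancel}, its source terms are
\begin{align*}
\sigma_0 = -2\mu \im \int_{\R^2} \bar w \, |u|^2 u \, db \, dy, \qquad \sigma_1 = -2\mu \re \int_{\R^2} \overline{\partial_b w} \, |u|^2 u \, db \, dy.
\end{align*}
For a compact interval $J$ with $t_* \in J \subset I$, the $L^1(J \times \R)$ norms of $\sigma_0$ and $\sigma_1$ are thus at most
\begin{align*}
D(J) := 2 \int_J \int (|w| + |\nabla w|) |u|^3 \, dx \, dt.
\end{align*}

Suppose that $D(J) \leq \alpha^2$. We have $\| h(t_*) \|_{L^2} \leq \alpha$ by Lemma \ref{lemsplit}, so the first identity in \eqref{laws} gives
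\begin{align}\label{mass}
m = \sup_{t \in J} \| h(t) \|_{L^2}^2 \leq 2\alpha^2.
\end{align}
To bound $B$, we integrate by parts in $b$ to see that
\begin{align*}
\im \int_{\R^2} \bar u \, \partial_b u \, db \, dy = \im \int_{\R^2} \left( \bar h \, \partial_b h + \bar w \, \partial_b w + 2 \bar h \, \partial_b w \right) db \, dy.
\end{align*}
We use \eqref{ends} for $u$ and \eqref{mbound} for $w$, noting that $\| w(t) \|_{\crit} \leq \| u(t_*) \|_{\crit} \leq A$. With \eqref{mass} and Lemma \ref{lemsplit}, this gives for $t \in J$
\begin{align*}
\| \cM[h(t)] \|_{L^\infty} \leq \| \cM[u(t)] \|_{L^\infty} + \| \cM[w(t)] \|_{L^\infty} + 2 \| h(t) \|_{L^2} \| \nabla w(t) \|_{L^2} \leq 5A^2.
\end{align*}
These bounds hold for every $\omega \in \Omega$. Hence \eqref{inter} and Lemma \ref{lemcoer} yield
\begin{align}\label{hfour}
\int_J \| h(t) \|_{L^4}^4 \, dt \lesssim A^2 \alpha^2.
\end{align}
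We now estimate $D(J)$ again, using $|u|^3 \lesssim |h|^3 + |w|^3$ and $\| h \|_{L^3}^3 \leq \| h \|_{L^2} \| h \|_{L^4}^2$. By Lemma \ref{lemsplit}, \eqref{mass}, \eqref{hfour}, and \eqref{hyp},
\begin{align*}
D(J) &\lesssim \int_J \left( \| w \|_{W^{1,\infty}} \| h \|_{L^2} \| h \|_{L^4}^2 + \| w \|_{W^{1,4}}^4 \right) dt \\
&\lesssim \alpha^2 \cdot A \alpha |J|^{1/2} + \alpha^4 |J| \\
&\lesssim \delta^{1/2} \alpha^2.
\end{align*}

Thus, if $\delta$ is a sufficiently small absolute constant, $D(J) \leq \alpha^2$ implies $D(J) \leq \alpha^2/2$. The quantity $D(J)$ vanishes for $J = \{t_*\}$ and depends continuously on the other endpoint of $J$. It follows that $D(I) \leq \alpha^2$, and so \eqref{hfour} holds with $J = I$. Finally,
$$
\int_I \| w(t) \|_{L^4}^4 \, dt \lesssim \alpha^4 |I| \leq \alpha^2.
$$
Adding this to \eqref{hfour} completes the proof.
\end{proof}

\section{Growth of the Critical Norm for Non--scattering Solutions}

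Throughout this section, until the proof of Theorem \ref{thm1}, $u$ is a solution to \eqref{nls} with
\begin{align}\label{nonscat}
\| u \|_{S([0,T_+))} = +\infty.
\end{align}
We first show that the quantity $\Theta$ from \eqref{theta} cannot be small. We then compare this with the upper bounds of Section 3, separately for $T_+ < +\infty$ and $T_+ = +\infty$. We write
$$
A(t) := 1 + \| u_0 \|_{\crit} + \| u(t) \|_{\crit}.
$$

\subsection{A lower bound for the $L^4_{t,x}$ norm}

In the following statement, the minimum is understood to be $1$ when $T_+ = +\infty$.

\begin{ppn}\label{prop3}
Assume \eqref{nonscat}. There exists $t_0 \in (0,T_+)$ such that for all $\tau > 0$ and $t$ with $t_0 + \tau \leq t < T_+$,
\begin{align}\label{lower}
\sum_{n \geq 0} \min \left\{ 1, \frac{T_+ - t + \tau}{2^n \tau} \right\}^{1/8} \Theta(t,2^n\tau)^{3/4} \gtrsim 1.
\end{align}
\end{ppn}

\begin{proof}
Let $Y(s) = \| u(s) \|_{L^4}$ for $0 \leq s < T_+$ and $Y(s) = 0$ for $s < 0$. Let $Y_0(s) = \| e^{is\cL} u_0 \|_{L^4}$, so that $Y_0 \in L^8(\R)$. Fix $t_1 \in (0,T_+)$, and for $s > t_1$ set
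\begin{align*}
Z(s) := \int_{-\infty}^{t_1} (s - s')^{-3/4} Y(s')^3 \, ds'.
\end{align*}
By \eqref{duhamel} and \eqref{disp}, for almost every $s \in (t_1,T_+)$,
\begin{align*}
Y(s) \lesssim Y_0(s) + Z(s) + \int_{t_1}^s (s-s')^{-3/4} Y(s')^3 \, ds'.
\end{align*}
By the Hardy--Littlewood--Sobolev inequality, convolution with $|s|^{-3/4}$ maps $L^{8/3}(\R)$ to $L^8(\R)$. Hence for $t_1 < T < T_+$,
\begin{align*}
\| Y \|_{L^8(t_1,T)} \lesssim \| Y_0 \|_{L^8(t_1,T_+)} + \| Z \|_{L^8(t_1,T_+)} + \| Y \|_{L^8(t_1,T)}^3.
\end{align*}
The left side is finite, continuous in $T$, and tends to $0$ as $T \rightarrow t_1$. So there is an absolute constant $\epsilon_0 > 0$ such that it stays bounded as $T \rightarrow T_+$ whenever the first two terms on the right are at most $\epsilon_0$. That would contradict \eqref{nonscat}. We choose $t_0 \in (0,T_+)$ with $\| Y_0 \|_{L^8(t_0,T_+)} \leq \epsilon_0$, and conclude that
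\begin{align}\label{zlower}
\| Z \|_{L^8(t_1,T_+)} > \epsilon_0 \quad \mbox{for every } t_1 \in [t_0,T_+).
\end{align}

Next we bound $Z$ in terms of $\Theta$. Let $\ell_n = 2^n \tau$ for $n \in \Z$. Write $Z = \sum_n Z_n$, where $Z_n$ is the contribution of $\ell_{n-1} < t_1 - s' \leq \ell_n$. By H\"older's inequality,
\begin{align*}
Z_n(s) \lesssim (s - t_1 + \ell_n)^{-3/4} \, \ell_n^{1/4} \left( \int_{t_1 - \ell_n}^{t_1} Y^4 \, ds' \right)^{3/4}
= (s - t_1 + \ell_n)^{-3/4} \, \ell_n^{5/8} \, \Theta(t_1,\ell_n)^{3/4}.
\end{align*}
We also have
$$
\int_{t_1}^{T_+} (s - t_1 + \ell_n)^{-6} \, ds \leq \ell_n^{-5} \min \left\{ 1, \frac{T_+ - t_1}{\ell_n} \right\}.
$$
Thus \eqref{zlower} implies
\begin{align}\label{allscales}
\sum_{n \in \Z} \min \left\{ 1, \frac{T_+ - t_1}{\ell_n} \right\}^{1/8} \Theta(t_1,\ell_n)^{3/4} \gtrsim 1 \quad \mbox{for every } t_1 \in [t_0,T_+).
\end{align}

It remains to choose $t_1$ so as to remove the scales below $\tau$. Let $t_0 + \tau \leq t < T_+$. The function $Y^4 \chi_{[t-\tau,t]}$ has integral $\tau^{1/2} \Theta(t,\tau)$. By the weak type $(1,1)$ inequality for its Hardy--Littlewood maximal function, there is a time $t_1 \in [t - \tau/2, t]$ such that
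\begin{align*}
\frac{1}{\ell} \int_{t_1 - \ell}^{t_1} Y^4 \, ds \lesssim \tau^{-1/2} \Theta(t,\tau) \quad \mbox{for all } 0 < \ell \leq \tau/2.
\end{align*}
This gives $\Theta(t_1,\ell_n) \lesssim 2^{n/2} \Theta(t,\tau)$ for $n \leq -1$. The sum of these terms in \eqref{allscales} is therefore $\lesssim \Theta(t,\tau)^{3/4}$, which is the term $n = 0$ in \eqref{lower}. For $n \geq 0$ we have $[t_1 - \ell_n,t_1] \subset [t - \ell_{n+1},t]$, so that $\Theta(t_1,\ell_n) \leq \sqrt 2 \, \Theta(t,\ell_{n+1})$. Since $T_+ - t_1 \leq T_+ - t + \tau$, the $n$th term in \eqref{allscales} is bounded by a constant times the $(n+1)$st term in \eqref{lower}. This proves \eqref{lower}.
\end{proof}

\subsection{The finite time blow--up case}

We now show that a solution near its blow--up time occupies every frequency up to the self--similar one.

\begin{ppn}\label{prop4}
Assume \eqref{nonscat} and $T_+ < +\infty$. Let $\tau_0 = (T_+ - t_0)/2$, with $t_0$ as in Proposition \ref{prop3}. Then
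\begin{align*}
A(t) \, \alpha_{u(t)}(\tau^{-1/2}) \gtrsim 1 \quad \mbox{whenever } 0 < T_+ - t \leq \tau \leq \tau_0.
\end{align*}
\end{ppn}

\begin{proof}
Fix such $t$ and $\tau$. Then $t - \tau \geq t_0$ and $T_+ - t + \tau \leq 2\tau$, so Proposition \ref{prop3} gives
\begin{align}\label{lower2}
\sum_{n \geq 0} 2^{-n/8} \Theta(t,2^n\tau)^{3/4} \gtrsim 1.
\end{align}
Let $\epsilon = A(t) \alpha_{u(t)}(\tau^{-1/2})$. We may assume that $\epsilon^2 \leq \delta$, with $\delta$ as in Proposition \ref{prop2}, since otherwise there is nothing to prove. For $n \geq 0$, set
\begin{align*}
I_n = [\max\{0,t - 2^n\tau\},t], \qquad N_n = 2^{-8n/15} \tau^{-1/2}.
\end{align*}
By \eqref{slow}, $A(t) \alpha_{u(t)}(N_n) \leq 2^{n/30} \epsilon$. Hence
\begin{align*}
A(t)^2 \alpha_{u(t)}(N_n)^2 N_n^2 |I_n| \leq 2^{n/15} \, 2^{-16n/15} \, 2^n \epsilon^2 = \epsilon^2 \leq \delta.
\end{align*}
We may thus apply Proposition \ref{prop2} on $I_n$, with $T = t_* = t$ and $N = N_n$. It yields
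\begin{align*}
\Theta(t,2^n\tau) \lesssim (2^n\tau)^{-1/2} N_n^{-1} \, 2^{n/15} \epsilon^2 = 2^{n/10} \epsilon^2.
\end{align*}
Inserting this in \eqref{lower2}, we obtain
$$
1 \lesssim \epsilon^{3/2} \sum_{n \geq 0} 2^{-n/8 + 3n/40} = \epsilon^{3/2} \sum_{n \geq 0} 2^{-n/20} \lesssim \epsilon^{3/2}.
$$
Therefore $\epsilon \gtrsim 1$.
\end{proof}

\subsection{The global case}

For a global solution we use the frequency envelope of the initial data.

\begin{ppn}\label{prop5}
Assume \eqref{nonscat} and $T_+ = +\infty$, and let $t_0$ be as in Proposition \ref{prop3}. Then for all $t \geq 2t_0$,
\begin{align}\label{glob1}
A(t) \, \alpha_{u_0}(t^{-1/2}) \gtrsim 1.
\end{align}
If $u_0 \in L^2$, then also
\begin{align}\label{glob2}
A(t) \, \| u_0 \|_{L^2} \gtrsim t^{1/4}.
\end{align}
\end{ppn}

\begin{proof}
We apply Proposition \ref{prop3} with $\tau = t/2$. By \eqref{theta}, $\Theta(t,2^n\tau) \leq 2^{(1-n)/2} \Theta(t,t)$ for all $n \geq 0$. So \eqref{lower} gives $\Theta(t,t) \gtrsim 1$, that is,
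\begin{align}\label{glob3}
\int_0^t \int |u|^4 \, dx \, ds \gtrsim t^{1/2}.
\end{align}
If $u_0 \in L^2$, this and Proposition \ref{prop1} give \eqref{glob2}.

In general, let $\epsilon = A(t) \alpha_{u_0}(t^{-1/2})$. If $\epsilon^2 > \delta$, then \eqref{glob1} holds. Otherwise Proposition \ref{prop2} applies with $T = t$, $t_* = 0$, $I = [0,t]$, and $N = t^{-1/2}$. It bounds the left side of \eqref{glob3} by a constant times $\epsilon^2 t^{1/2}$, and again $\epsilon \gtrsim 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The three cases exclude one another, because a solution that scatters is bounded in $\crit$ as $t \rightarrow +\infty$. If $\| u \|_{S([0,T_+))} < +\infty$, then (i) holds by Proposition \ref{lwp}(a). So we assume \eqref{nonscat}.

Suppose that $T_+ < +\infty$ and $0 < T_+ - t < \tau_0$. By \eqref{square} and Proposition \ref{prop4},
\begin{align*}
16 A(t)^4 \geq \int_{\tau_0^{-1/2}}^{(T_+-t)^{-1/2}} A(t)^2 \alpha_{u(t)}(N)^2 \, \frac{dN}{N} \gtrsim \log \frac{\tau_0}{T_+ - t}.
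\end{align*}
In particular $A(t) \rightarrow +\infty$ as $t \rightarrow T_+$. For $t$ close to $T_+$ we then have $A(t) \leq 2 \| u(t) \|_{\crit}$, and the last logarithm is at least $\frac12 |\log(T_+-t)|$. This proves \eqref{lograte} with an absolute constant, so (ii) holds.

Suppose that $T_+ = +\infty$. Since $\alpha_{u_0}(N) \rightarrow 0$ as $N \rightarrow 0$, \eqref{glob1} shows that $\| u(t) \|_{\crit} \rightarrow +\infty$. Thus $A(t) \leq 2 \| u(t) \|_{\crit}$ for large $t$, and if $u_0 \in L^2$, then \eqref{powerrate} follows from \eqref{glob2}. So (iii) holds.

Finally, $\overline{u(-t,x)}$ solves \eqref{nls} with data $\overline{u_0}$, which gives the statement for negative times.
\end{proof}

\end{document}
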